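\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thK}{Karpukhin--Nadirashvili--Penskoi--Polterovich's Theorem}
\newtheorem*{thD}{Cell Decomposition Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{co}[lemma]{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tpi}{\frac{1}{2\pi i}}
\title{\bf V-states of finite Morse index for the planar Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the V-states of the planar Euler equations with a given Morse index form finitely many real analytic families. Nothing is assumed about topology, symmetry, relative size of the boundary curves or closeness to a known solution. The index is that of the energy in Kelvin's variational principle. We also show that a V-state of index zero has at most two components and no holes. In particular, no doubly connected V-state satisfies Kelvin's stability criterion.
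\end{abstract}

\section{Introduction}

The vorticity $\omega$ of an ideal incompressible fluid in the plane evolves according to
$$
\partial_t\omega+v\cdot\nabla\omega=0,\qquad
v(z,t)=\frac{i}{2\pi}\int_\C\frac{\omega(\zeta,t)}{\overline z-\overline\zeta}\,dA(\zeta).
$$
A V-state with angular velocity $\Omega$ is a bounded open set $D$ such that $\chi_D(e^{-i\Omega t}z)$ is a solution. We fix $0<\alpha<1$ and assume that $\Gamma=\partial D$ consists of disjoint Jordan curves $\Gamma_1,\dots,\Gamma_N$ of class $C^{1+\alpha}$, with $D$ on one side of each. The set $D$ need not be connected. We regard $\Omega$ as part of the V-state and take $0<\Omega<1/2$, because outside this range there are only radial solutions \cite{GPSY,FWZ}.

Inside this range there are many V-states besides discs, annuli and Kirchhoff's ellipses. Burbea \cite{B} found branches bifurcating from the disc (see also \cite{HMV}), which were continued globally in \cite{HMW}. Hmidi, de la Hoz, Mateu and Verdera \cite{HHMV} obtained doubly connected branches from annuli. They observed numerically that some of these return to the annulus, while others seem to develop singularities. One also knows V-states with distant components \cite{HM} and with any number of small holes \cite{XZ}, as well as rotating patches with corners \cite{HTZ}. Each of these results deals with a particular family. The global organization of V-states, and the ways in which they can degenerate, are among the open problems discussed in the monograph \cite{H}. Our purpose is to describe the set of V-states as a whole.

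We sort V-states by means of a variational principle due to Kelvin \cite{K}. The energy and the angular impulse of $D$ are
$$
E=-\frac1{4\pi}\int_D\int_D\log|z-\zeta|\,dA(z)\,dA(\zeta),\qquad J=\int_D|z|^2\,dA .
$$
A V-state is a critical point of $E+\frac\Omega2J$ under area preserving deformations. Let $\vec n$ be the exterior unit normal and set
$$
u(z)=\frac\Omega2|z|^2-\frac1{2\pi}\int_D\log|z-\zeta|\,dA(\zeta),\qquad
q=-\frac{\partial u}{\partial\vec n}\quad\text{on }\Gamma .
$$
The second variation along a deformation with normal velocity $h$ is $-Q(h)$, where
$$
Q(h)=\int_\Gamma q\,h^2\,ds+\frac1{2\pi}\int_\Gamma\int_\Gamma\log|z-\zeta|\,h(z)h(\zeta)\,ds(z)\,ds(\zeta).
$$
A real function $h\in L^2(\Gamma)$ is \emph{admissible} if it preserves to first order the area enclosed by each curve, the center of mass and $J$, that is,
\begin{equation}\label{adm}
\int_{\Gamma_j}h\,ds=0\quad(1\le j\le N),\qquad\int_\Gamma z\,h\,ds=0,\qquad\int_\Gamma|z|^2h\,ds=0 .
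\end{equation}
The \emph{index} of the V-state is the supremum of the dimensions of spaces of admissible functions on which $Q$ is negative definite. It counts the directions in which the energy can be increased. Kelvin's stability criterion, which underlies the theorems of \cite{WP,T}, requires index zero.

By an \emph{analytic family} we mean a set of V-states parametrized, not necessarily injectively, by a connected finite dimensional real analytic manifold, in such a way that $\Omega$ and parametrizations of the curves $\Gamma_j$ are analytic maps into $\R$ and $C^{1+\alpha}$. The following is our main theorem. A more precise version comes below.

\begin{thA}
For each integer $k\ge0$, the set of all V-states of index $k$ is a finite union of analytic families.
\end{thA}

Every V-state without holes has finite index. Thus Theorem A covers, in particular, all simply connected V-states.

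The closest earlier work is that of Cao, Wang and Wang \cite{CWW} on global maximizers of the energy in a bounded Jordan domain. They prove that the components of such a patch are simply connected and have analytic boundary, and that in a convex domain there are finitely many maximizers of each area. Their tools include the second variation, the lower bound $4\pi$ in \eqref{iso} below, and an analytic reduction. The use of the second variation to exclude singular points goes back to \cite{MW,CKT}. That a bound on the index gives compactness is known for Stokes waves \cite{BDT,Sh} and, together with an area bound, for minimal hypersurfaces \cite{Sp}. Here we deal with critical points of any index, and they do not form a compact set, even modulo dilations: holes may shrink to points and components may move apart, at several scales at once.

The proof rests on a kinematic quantity. In the rotating frame $q$ is the signed speed of the particles on $\Gamma$. When $q\ge0$ set
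$$
T_j=\int_{\Gamma_j}\frac{ds}{q},\qquad T=T_1+\dots+T_N .
$$
Then $T_j$ is the time a particle takes to go round $\Gamma_j$, and we call $T$ the \emph{period} of the V-state. We show that the period controls each boundary curve at its own scale (section 3) and that the index controls the period (sections 4 and 5). In section 6 we parametrize the curves by time and write the equations in variables in which they remain analytic as the scales separate. Finiteness then follows from subanalytic geometry.

Let $\V(T_0)$ be the set of V-states with $q>0$ on $\Gamma$ and $T\le T_0$. The next statement contains Theorem A.

\begin{thB}
\textup{(i)} A V-state has finite index if and only if $q>0$ on $\Gamma$. If its index is $k$, then
$$
N\le k+2,\qquad T\le8\pi(k+N+3).
$$
\textup{(ii)} For each $T_0$, the set $\V(T_0)$ is a finite union of analytic families, on each of which the index is constant.
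\end{thB}

The linear growth in (i) is optimal. For the unit disc $T=4\pi/(1-2\Omega)$, and the index is twice the number of integers $l$ with $2\le l<T/4\pi$.

Our last theorem deals with index zero. It applies to every V-state on the branches found in \cite{HHMV}, however far from the annulus.

\begin{thC}
A V-state of index zero has at most two components, and they are simply connected. In particular, every doubly connected V-state has positive index.
\end{thC}

\section{The equation of a V-state}

Put $\mu=2\Omega\in(0,1)$ and identify $\nabla u$ with $u_x+iu_y$. Orient $\Gamma$ so that $D$ lies on the left. Then $\Delta u=\mu-\chi_D$ and, by Green's formula,
\begin{equation}\label{grad}
\overline{\nabla u(z)}=\frac12\big(\mu\overline z+I(z)\big),\qquad
I(z)=\tpi\int_\Gamma\frac{\overline\zeta-\overline z}{\zeta-z}\,d\zeta .
\end{equation}
The velocity in the rotating frame is $-i\nabla u$. Hence $D$ is a V-state exactly when $u$ is constant on each $\Gamma_j$ (see \cite[section 2]{HHMV}), and then $\nabla u=-q\,\vec n$ on $\Gamma$. Dilations map V-states to V-states and preserve $\Omega$, the $T_j$ and the index.

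Let $D_j$ be the Jordan domain enclosed by $\Gamma_j$. Let $d_j$ and $L_j$ be the diameter and the length of $\Gamma_j$, and set $P_j=\int_{\Gamma_j}q\,ds$. Since $|\Delta u|\le1$, the divergence theorem gives $|P_j|\le|D_j|\le d_j^2$. For a bounded component $R$ of $\C\setminus\Gamma$ it gives
\begin{equation}\label{flux}
\sum_{\Gamma_j\subset\partial R}P_j=
\begin{cases}(1-\mu)|R|,&R\subset D,\\ \mu|R|,&R\cap D=\emptyset.\end{cases}
\end{equation}
If $q\ge0$ and $T_j<\infty$, the isoperimetric and Cauchy--Schwarz inequalities yield
\begin{equation}\label{iso}
4\pi|D_j|\le L_j^2\le T_jP_j\le T_j|D_j|,\qquad\text{and so}\qquad T_j\ge4\pi .
\end{equation}

When $q>0$ we can parametrize $\Gamma_j$ on $\T=\R/\mathbb Z$ by a solution of
\begin{equation}\label{time}
z_j'(t)=-iT_j\,\nabla u(z_j(t)).
\end{equation}
Conversely, suppose that embedded curves $z_j$ form the oriented boundary of a set $D$ and satisfy \eqref{time} for some numbers $T_j>0$. Then $D$ is a V-state, $q>0$, and $T_j=\int_{\Gamma_j}ds/q$.

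Finally, for $h\in L^2(\Gamma)$ with zero integral, let $V_h(z)=-\frac1{2\pi}\int_\Gamma\log|z-\zeta|\,h(\zeta)\,ds(\zeta)$. Then $-\Delta V_h=h\,ds$ and $\nabla V_h=O(|z|^{-2})$ at $\infty$, so that
\begin{equation}\label{QV}
Q(h)=\int_\Gamma q\,h^2\,ds-\int_\C|\nabla V_h|^2\,dA .
\end{equation}

\section{The boundary curves at their own scale}

The usual log-Lipschitz estimate for $\nabla u$ involves the size of the whole patch, and it degenerates near a small boundary curve. The equation of V-states removes this defect. In this section $C$ denotes absolute constants.

\begin{lemma}\label{LL}
Assume that $q\ge0$ on $\Gamma_j$ and let $p\in\Gamma_j$. For $z,z'\in B(p,2d_j)$,
\begin{equation}\label{ll}
|\nabla u(z)|\le Cd_j,\qquad|\nabla u(z)-\nabla u(z')|\le C|z-z'|\log\frac{8d_j}{|z-z'|}.
\end{equation}
If in addition $T_j<\infty$, then $q\ge d_j\exp(-e^{CT_j})$ on $\Gamma_j$.
\end{lemma}

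\begin{proof}
After a dilation, $d_j=1$. Let $u_1$ be the contribution of $D\setminus B(p,4)$ to $u$. On $B(p,2)$ the function $u_1$ is harmonic, and its third derivatives are bounded by $C\int_{|\zeta|>2}|\zeta|^{-3}dA\le C$. The gradient of $u-u_1$ satisfies the second inequality in \eqref{ll}, by the standard estimate for bounded vorticity supported in $B(p,4)$. Therefore, for some $\gamma\in\C$,
$$
\nabla u(z)=\nabla u(p)+\gamma\,\overline{(z-p)}+r(z),\qquad z\in B(p,2),
$$
where $r(p)=0$ and $r$ satisfies the second inequality in \eqref{ll}. In particular $|r|\le C$.

We claim that $|\gamma|\le C$. If $\gamma\ne0$, there is a point $z_0\in\C$ such that $q(z)\ge|\gamma||z-z_0|-C$ on $\Gamma_j$. Some point of $\Gamma_j$ is at distance at least $1/2$ from $z_0$, so an arc of length $1/4$ is at distance at least $1/4$ from $z_0$. As $q\ge0$ on the rest of the curve,
$$
\frac14\Big(\frac{|\gamma|}4-C\Big)\le P_j\le1 .
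$$
This proves the claim and the second inequality in \eqref{ll}. The first follows, because $\delta:=\min_{\Gamma_j}q\le P_j/L_j\le1/2$.

Measure the arc length $s$ from a point where $q=\delta$. For $0<s\le1$ we have $q\le\delta+Cs\log(8/s)$. Hence, whenever $\delta<\delta'<1$,
$$
CT_j\ge\int_{\delta'}^1\frac{ds}{s\log(8/s)}=\log\log\frac8{\delta'}-\log\log8 .
$$
Let $\delta'\to\delta$ and use $T_j\ge4\pi$.
\end{proof}

For a V-state with $q>0$, parametrized as in \eqref{time}, we write
$$
z_j=p_j+d_jw_j,\qquad p_j=z_j(0),\qquad w_j(0)=0 .
$$
We fix $\beta\in(\alpha,1)$ and denote by $|t-s|$ the distance in $\T$.

\begin{lemma}\label{geo}
Given $T_0$ there is $c>0$ such that every V-state in $\V(T_0)$ satisfies
$$
\|w_j\|_{C^{1+\beta}}\le\frac1c,\qquad|w_j(t)-w_j(s)|\ge c|t-s|,\qquad
\operatorname{dist}(\Gamma_j,\Gamma_l)\ge c\max(d_j,d_l)\quad(j\ne l).
$$
\end{lemma}

\begin{proof}
Let $d_j=1$. By \eqref{iso}, \eqref{time} and Lemma \ref{LL}, $|w_j'|=T_jq$ is bounded above and below, and $w_j'$ is log-Lipschitz, with constants depending only on $T_0$. This gives the first inequality.

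Take $p\in\Gamma_j$ and call vertical the direction of $\vec n(p)$. Let $S$ be the open square with center $p$ and with horizontal and vertical sides of length $2\rho$. By Lemma \ref{LL} we can choose $\rho=\rho(T_0)>0$ so that $|\nabla u-\nabla u(p)|\le q(p)/4$ on $S$. Then $\{u=u(p)\}\cap S$ is a graph over the whole base of $S$, with slope at most $1/3$. The set $\Gamma_j\cap S$ is non-empty, open and closed in this graph, and so it is the whole graph.

Since $q>0$ on all of $\Gamma$, the normal $\vec n=-\nabla u/q$ has positive vertical component at every point of $\Gamma\cap S$. A vertical segment in $S$, traversed upwards, therefore leaves $D$ each time it meets $\Gamma$. Hence it meets $\Gamma$ at most once, and $\Gamma\cap S=\Gamma_j\cap S$. This proves the third inequality. Moreover, two points of $\Gamma_j$ at distance $r<\rho$ are joined by an arc of length at most $2r$. Together with the lower bound for $|w_j'|$, this proves the second.
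\end{proof}

\section{The index bounds the period}

If $q>0$, then $Q$ is a compact perturbation of a coercive form and the index is finite. If $q<0$ on an arc, then by \eqref{QV} $Q$ is negative on the admissible functions supported there, and the index is infinite. For the case $q\ge0$ we use the following result of \cite{KNPP}.

\begin{thK}
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Laplacian of a smooth metric of area $a$ on the sphere $S^2$. Then $\lambda_l\,a\le8\pi l$ for all $l\ge1$.
\end{thK}

We identify $S^2$ with $\C\cup\{\infty\}$ and recall that the Dirichlet integral is conformally invariant.

\begin{lemma}\label{sph}
Let $\sigma$ be a measure on $\Gamma$ with positive continuous density, and suppose that $\sigma(\Gamma)>8\pi l$ for an integer $l\ge1$. Then there is a space of dimension $l+1$ of smooth real functions on $S^2$ whose non-zero elements satisfy $\int|\nabla f|^2dA<\int f^2d\sigma$.
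\end{lemma}

\begin{proof}
Let $\sigma_\varepsilon$ be the smooth positive measure obtained from $\sigma$ by the heat flow of the round sphere at time $\varepsilon$. It is the area element of a conformal metric of area $\sigma(\Gamma)$. On the span of the first $l+1$ eigenfunctions of this metric,
$$
\int|\nabla f|^2dA\le\theta\int f^2d\sigma_\varepsilon,\qquad\theta=\frac{8\pi l}{\sigma(\Gamma)}<1 .
$$
By the trace theorem $\sigma$ lies in the dual of $W^{1,3/2}(S^2)$, and so $\sigma_\varepsilon\to\sigma$ in the norm of that dual. By the Sobolev and Poincar\'e inequalities,
$$
\|f^2\|_{W^{1,3/2}}\le C\|f\|^2_{H^1}\le C_\sigma\Big(\int|\nabla f|^2dA+\int f^2d\sigma\Big).
$$
Thus $(1-o(1))\int|\nabla f|^2dA\le(\theta+o(1))\int f^2d\sigma$ on that span, and any small $\varepsilon$ will do.
\end{proof}

Assume now that $q\ge0$ and that the index $k$ is finite. Fix $\delta>0$ and take $d\sigma=ds/(q+\delta)$ and $l=k+N+3$. Suppose that $\sigma(\Gamma)>8\pi l$. To each $f$ in the space given by Lemma \ref{sph} associate the function $h=f/(q+\delta)$ on $\Gamma$. This map is injective, and the $N+3$ real conditions \eqref{adm} hold on a subspace of dimension at least $k+1$. For $f\ne0$ in that subspace put $M=\int f^2d\sigma$. Then
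$$
M=\int_\Gamma fh\,ds=\int_\C\nabla f\cdot\nabla V_h\,dA<M^{1/2}\|\nabla V_h\|_{L^2},
$$
whence
$$
\int_\C|\nabla V_h|^2dA>M=\int_\Gamma(q+\delta)h^2\,ds .
$$
By \eqref{QV}, $Q(h)<0$, which contradicts the definition of $k$. Therefore $\sigma(\Gamma)\le8\pi l$, and letting $\delta\to0$ we get $T\le8\pi(k+N+3)$. Lemma \ref{LL} now shows that $q>0$. This proves Theorem B\,(i), except for the bound on $N$.

\section{Holomorphic variations}

We average the second variation over complex lines. This device is familiar from the index theory of planar central configurations \cite{P}.

Call $F$ a \emph{test function} if it is holomorphic on $\C\setminus\Gamma$, continuous up to $\Gamma$ from each side, $O(|z|^{-3})$ at $\infty$, and $\int_{\Gamma_j}[F]\,dz=0$ for each $j$. Here $[F]$ is the boundary value from $D$ minus that from the complement. Define the Hermitian form
$$
H(F)=\int_\Gamma q\,\big|[F]\big|^2ds-\int_\C|F|^2dA .
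$$

\begin{lemma}\label{herm}
If $H$ is negative definite on a space of test functions of complex dimension $n$, then the index is at least $n-2$.
\end{lemma}

\begin{proof}
Set $h=[F]\,\vec n$, so that $h\,ds=-i[F]\,dz=-2\overline\partial F$ as distributions. The function $2\partial V_h-F$ is entire and vanishes at $\infty$, and so $2\partial V_h=F$. Integrating by parts,
$$
\int_\C\big(|\nabla V_{\Rea h}|^2+|\nabla V_{\Ima h}|^2\big)dA=4\int_\C|\partial V_h|^2dA=\int_\C|F|^2dA .
$$
Hence $Q(\Rea h)+Q(\Ima h)=H(F)$. The integral of $h$ over each $\Gamma_j$ vanishes, and $\int_\Gamma zh\,ds=0$ by Cauchy's theorem. Under the two complex linear conditions $\int_\Gamma\overline zh\,ds=\int_\Gamma|z|^2h\,ds=0$, both $\Rea h$ and $\Ima h$ are admissible. Thus the Hermitian extension of $Q$ to the complexified admissible space has index at least $n-2$. A real form and its Hermitian extension have the same index.
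\end{proof}

\subsection{The number of boundary curves}

Let the index $k$ be finite, so that $q>0$. The set $\C\setminus\Gamma$ has $N$ bounded components. Let $W$ be the space of functions equal to a constant $F_R$ on each bounded component $R$ and to $0$ on the unbounded one. For $a,b\in\C$,
\begin{equation}\label{ab}
|a-b|^2\le\frac{|a|^2}{1-\mu}+\frac{|b|^2}{\mu},
\end{equation}
with equality only if $\mu a+(1-\mu)b=0$. Apply this on each $\Gamma_j$, with $a$ the value of $F\in W$ on the side of $D$ and $b$ the value on the other side. By \eqref{flux},
$$
\int_\Gamma q\,\big|[F]\big|^2ds\le\sum_R|R|\,|F_R|^2=\int_\C|F|^2dA .
$$
If equality holds and $F$ vanishes on one side of a curve, then it vanishes on the other. Starting from the unbounded component we get $F=0$. Thus $H$ is negative definite on $W$, and Lemma \ref{herm} gives $N\le k+2$. The proof of Theorem B\,(i) is complete.

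\subsection{Doubly connected V-states}

We now prove Theorem C. If the index is zero, then $q>0$ and $N\le2$. It remains to exclude the case $D=D_1\setminus\overline{D_2}$. Here $W$ is spanned by $\chi_D$ and $\chi_{D_2}$, and \eqref{flux} gives
\begin{equation}\label{P12}
P_2=\mu|D_2|,\qquad P_1=(1-\mu)|D|-\mu|D_2|.
\end{equation}
By Lemma \ref{herm} it is enough to find a test function $F$ such that $H$ is negative on $F+W$.

\medskip\noindent\emph{The case $\mu<1/2$.} We deform the hole. By Szeg\H o's centering lemma \cite{Sz}, there is a conformal map $\varphi$ of $D_2$ onto the unit disc with $\int_{D_2}\varphi\,dA=0$. Take $F=\varphi\chi_{D_2}$. Since $u$ is constant on $\Gamma_2$, Green's formula gives $\int_{\Gamma_2}q\varphi\,ds=\mu\int_{D_2}\varphi\,dA=0$. Hence $F$ is $H$-orthogonal to $W$. If $(\varphi^{-1})'(\zeta)=\sum a_n\zeta^n$, then
$$
\int_{D_2}|\varphi|^2dA=\pi\sum_{n\ge0}\frac{|a_n|^2}{n+2}\ge\frac\pi2\sum_{n\ge0}\frac{|a_n|^2}{n+1}=\frac{|D_2|}2 .
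$$
So $H(F)\le(\mu-\frac12)|D_2|<0$, as required.

\medskip\noindent\emph{The case $\mu\ge1/2$.} We deform the outer boundary. After a dilation there is a conformal map $\Phi$ of $\{|\zeta|>1\}$ onto $\C\setminus\overline{D_1}$ with
$$
\Phi'(\zeta)=\sum_{n\ge0}c_n\zeta^{-n},\qquad c_0=1,\quad c_1=0 .
$$
By the area theorem $|D_1|=\pi(1-\tau)$, where $\tau=\sum_{n\ge2}|c_n|^2/(n-1)$. Let $F=(\Phi^{-1})^{-3}$ outside $D_1$ and $F=0$ in $D_1$. In polar coordinates one finds
$$
Y:=\int|F|^2dA=\pi\sum_{n\ge0}\frac{|c_n|^2}{n+2}\ge\frac\pi2,\qquad
m:=\int F\,dA=\pi\sum_{n\ge0}\frac{c_n\overline{c_{n+3}}}{n+2}.
$$
Green's formula outside $D_1$ gives $\int_{\Gamma_1}qF\,ds=\mu m$, the contribution of a large circle $|z|=r$ being $O(1/r)$. Note that $|F|=1$ on $\Gamma_1$. Using also the Cauchy--Schwarz inequality and \eqref{P12}, we obtain
\begin{equation}\label{three}
|m|\le2P_1,\qquad|m|^2\le\pi\tau Y,\qquad P_1<\frac\pi2(1-\tau).
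\end{equation}
For $a,b\in\C$, \eqref{ab} and \eqref{P12} give
\begin{align*}
H(F+a\chi_D+b\chi_{D_2})&=\int_{\Gamma_1}q|a-F|^2ds+P_2|a-b|^2-|D||a|^2-|D_2||b|^2-Y\\
&\le P_1-Y-2\mu\Rea(\overline am)-\frac{\mu}{1-\mu}P_1|a|^2\\
&\le P_1-Y+\frac{\mu(1-\mu)|m|^2}{P_1}\ \le\ P_1+\frac{|m|^2}{4P_1}-Y .
\end{align*}
If $P_1<Y/2$, then by \eqref{three} the last expression is at most $2P_1-Y<0$. If $P_1\ge Y/2$, it is at most $P_1+\pi\tau/2-Y<\pi/2-Y\le0$. Theorem C is proved.

\section{Reduction to finite dimensions}

In this section we prove Theorem B\,(ii). For $j\ne l$ let $\kappa_{jl}\in\{0,\pm1\}$ be the winding number of $\Gamma_l$ around the points of $\Gamma_j$. The \emph{type} of a V-state consists of $N$, the $\kappa_{jl}$ and the orientations of the curves. By \eqref{iso}, $N\le T_0/4\pi$ on $\V(T_0)$. So only finitely many types occur, and we fix one of them.

\subsection{The rescaled system}

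For $j\ne l$ set
\begin{equation}\label{x}
x_{jl}=\frac{d_j}{p_l-p_j}
\end{equation}
and $\Delta_{jl}(t,s)=1-x_{jl}w_j(t)-x_{lj}w_l(s)$. Then
\begin{equation}\label{diff}
z_l(s)-z_j(t)=(p_l-p_j)\,\Delta_{jl}(t,s).
\end{equation}
Define
\begin{gather*}
\mathcal I(w)(t)=\tpi\int_\T\frac{\overline{w(s)}-\overline{w(t)}}{w(s)-w(t)}\,w'(s)\,ds,\qquad
K_{jl}=-\frac{x_{lj}}{2\pi i}\int_\T\frac{\overline{w_l(s)}\,w_l'(s)}{\Delta_{jl}(0,s)}\,ds,\\
R_{jl}(t)=\frac{x_{lj}^2\,w_j(t)}{2\pi i}\int_\T\frac{\overline{w_l(s)}\,w_l'(s)}{\Delta_{jl}(t,s)\,\Delta_{jl}(0,s)}\,ds .
\end{gather*}
The contribution of $\Gamma_j$ to $I(z_j(t))$ is $d_j\mathcal I(w_j)(t)$. That of $\Gamma_l$, $l\ne j$, is
$$
\kappa_{jl}\big(\overline{p_l}-\overline{z_j(t)}\big)+\frac{d_l^2}{p_l-p_j}\,\tpi\int_\T\frac{\overline{w_l}\,w_l'}{\Delta_{jl}(t,s)}\,ds
=\kappa_{jl}\big(\overline{p_l}-\overline{z_j(t)}\big)+d_lK_{jl}+d_jR_{jl}(t),
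$$
as one sees by adding and subtracting the value of the integral at $t=0$. In view of \eqref{grad}, equation \eqref{time} becomes
\begin{equation}\label{shape}
\overline{w_j'}=\frac{iT_j}2\Big[U_j+\Big(\mu-\sum_{l\ne j}\kappa_{jl}\Big)\overline{w_j}+\mathcal I(w_j)+\sum_{l\ne j}R_{jl}\Big],
\end{equation}
where the constants $U_j\in\C$ are given by
\begin{equation}\label{U}
d_jU_j=\mu\,\overline{p_j}+\sum_{l\ne j}\Big(\kappa_{jl}(\overline{p_l}-\overline{p_j})+d_lK_{jl}\Big).
\end{equation}
The positions $p_j$ and the sizes $d_j$, on which we have no bounds, do not appear in \eqref{shape}. They enter only through the finitely many relations \eqref{x} and \eqref{U}, and they do so algebraically. We therefore put these relations aside and treat
$$
X=(w_j,T_j,U_j,x_{jl},\mu)
$$
as the unknown in \eqref{shape}.

\subsection{The Banach spaces}

We take $w_j$ in $C^{1+\alpha}(\T)$ with $w_j(0)=0$, and consider all spaces over $\R$. Let $\mathcal O$ be the open set of those $X$ for which each $w_j$ is an embedding and no $\Delta_{jl}$ vanishes. Write \eqref{shape} as $\mathcal F(X)=0$, with $\mathcal F:\mathcal O\to C^\alpha(\T)^N$.

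\begin{lemma}\label{fred}
The map $\mathcal F$ is real analytic and its derivative is Fredholm at each point. The points $X$ arising from V-states of the given type in $\V(T_0)$ have compact closure $\mathcal K$ in $\mathcal O$.
\end{lemma}

\begin{proof}
We show that the right-hand side of \eqref{shape} is analytic with values in $C^\beta(\T)$. For $R_{jl}$ this holds because $C^{1+\alpha}(\T^2)$ is a Banach algebra. For $\mathcal I$, consider the submultiplicative norm on kernels
$$
\|G\|_*=\sup_{t\ne s}|G(t,s)|+\sup_{t\ne s}|t-s|\,|\partial_tG(t,s)| .
$$
By \cite[Lemma 4]{HMV}, which is also Lemma 1 of \cite{HHMV}, the integral operator with kernel $G$ maps $L^\infty$ to $C^\beta$ with norm at most $C_\beta\|G\|_*$. Write $\delta g=g(s)-g(t)$. If $w$ is an embedding, then the kernels $\delta g/\delta w$ and $\overline{\delta g}/\delta w$ have norm at most $C_w\|g\|_{C^1}$. So for small $g$ the expansion
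$$
\frac{\overline{\delta w+\delta g}}{\delta w+\delta g}=\frac{\overline{\delta w+\delta g}}{\delta w}\sum_{n\ge0}\Big(-\frac{\delta g}{\delta w}\Big)^n
$$
converges geometrically in $\|\cdot\|_*$, and $\mathcal I$ is analytic. The inclusion $C^\beta\subset C^\alpha$ is compact and $w\mapsto\overline{w'}$ is Fredholm, which proves the first assertion.

For a V-state in $\V(T_0)$, Lemma \ref{geo} places the $w_j$ in a compact set of embeddings in $C^{1+\alpha}$ and gives $|x_{jl}|\le1/c$. It also gives
$$
|p_l-p_j|\le|z_l(s)-z_j(t)|+d_j+d_l\le(1+2/c)\,|z_l(s)-z_j(t)|,
$$
so that $|\Delta_{jl}|\ge(1+2/c)^{-1}$. Finally $0<\mu<1$ and $4\pi\le T_j\le T_0$, and \eqref{shape} at $t=0$ bounds $U_j$.
\end{proof}

We apply the Lyapunov--Schmidt reduction at a point $X^*\in\mathcal K$. Let $\Pi$ be a bounded projection onto the range of $D\mathcal F(X^*)$. By the analytic implicit function theorem, near $X^*$ the set $\{\Pi\mathcal F=0\}$ is a finite dimensional analytic manifold. Parametrize it by a map $X(\xi)$ which is analytic in a neighborhood of a small closed cube $B$ centered at $0$, with $X(0)=X^*$. The function $g(\xi)=(1-\Pi)\mathcal F(X(\xi))$ is analytic and takes values in a finite dimensional space. The set
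$$
\{X(\xi):\xi\in B,\ g(\xi)=0\}
$$
is a neighborhood of $X^*$ in $\mathcal F^{-1}(0)$. Finitely many of these sets cover $\mathcal K$.

\subsection{Finitely many families}

A subset of a Euclidean space is called \emph{definable} if it is obtained from semialgebraic sets, and from graphs over closed cubes of functions analytic near those cubes, by finitely many products, unions, complements and projections. A function is definable if its graph is. These are the sets and functions of the o-minimal structure $\R_{\rm an}$, for which the following holds \cite{DM1,DM2}.

\begin{thD}
Finitely many definable subsets of $\R^n$ can be partitioned simultaneously into finitely many analytic cells. An analytic cell is a definable connected real analytic submanifold, and its non-empty fibers under the projection onto the first $r$ coordinates are again analytic cells.
\end{thD}

For each of our cubes $B$, let $\Sigma$ be the set of $(\xi,p,d)\in B\times\C^N\times(0,\infty)^N$ such that the $p_j$ are distinct, $g(\xi)=0$, and the components of $X(\xi)$ satisfy
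$$
0<\mu<1,\qquad T_j>0,\qquad T_1+\dots+T_N\le T_0,
$$
as well as \eqref{x} and \eqref{U}. The quantities $\mu,T_j,U_j,x_{jl},K_{jl}$ are analytic in $\xi$, and so $\Sigma$ is definable. By construction, every V-state of the given type in $\V(T_0)$ comes from a point of one of the sets $\Sigma$.

Conversely, take a point of $\Sigma$ and put $z_j=p_j+d_jw_j$. These curves are embedded, and they are disjoint by \eqref{diff}. The orientation of $w_j$ and the winding number of $s\mapsto\Delta_{jl}(0,s)$ around $0$ are locally constant on $\mathcal O$. Since $B$ is connected and $X^*\in\mathcal K$, the curves have the given type. The type determines the sum of the winding numbers of all the curves on either side of each of them. This sum is therefore $1$ on the left and $0$ on the right, and the curves form the oriented boundary of a bounded open set $D$. Equations \eqref{x}, \eqref{shape} and \eqref{U} give back \eqref{time}. Hence $D\in\V(T_0)$.

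Decomposing each $\Sigma$ into cells, we find that $\V(T_0)$ is a finite union of analytic families.

\subsection{The index is definable}

To finish the proof of Theorem B it suffices to show that the index is a definable function on $\Sigma$ taking finitely many values. We can then choose the cells inside its level sets.

On $\Gamma_j$ write $h\,ds=\phi_j(t)\,dt$. The $N$-tuples $\phi$ of real functions in $L^2(\T)$ with mean zero form a fixed Hilbert space $\mathcal H$. Since $ds=T_jq\,dt$, on this space
\begin{align*}
Q=\sum_j\frac1{T_j}\int\phi_j^2\,dt
&+\frac1{2\pi}\sum_j\iint\log|w_j(t)-w_j(s)|\,\phi_j(t)\phi_j(s)\,dt\,ds\\
&+\frac1{2\pi}\sum_{j\ne l}\iint\log|\Delta_{jl}(t,s)|\,\phi_j(t)\phi_l(s)\,dt\,ds .
\end{align*}
This form depends only on $\xi$. It is analytic in $\xi$, as one sees by expanding $\log(1+\delta g/\delta w)$ as in Lemma \ref{fred}. It is a compact perturbation of a coercive form. Hence, if the cubes were chosen small enough, there is a splitting $\mathcal H=\mathcal H_0\oplus\mathcal H_1$ with $\dim\mathcal H_0<\infty$ such that $Q$ is coercive on $\mathcal H_1$ for all $\xi$ near $B$.

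The three remaining conditions in \eqref{adm} read $\ell(\phi)=0$, where $\ell:\mathcal H\to\R^3$ is polynomial in the real coordinates of $(p,d)$, with coefficients analytic in $\xi$. Consider the bordered form
$$
\widetilde Q(\phi,\eta)=Q(\phi)+2\eta\cdot\ell(\phi),\qquad\eta\in\R^3 .
$$
By elementary linear algebra, the index of $\widetilde Q$ is the index of $Q$ on $\ker\ell$ plus the rank of $\ell$. Completing the square in the $\mathcal H_1$ variable reduces $\widetilde Q$ to a symmetric matrix on $\mathcal H_0\times\R^3$ with the same index. The entries of this matrix, and those of the Gram matrix of $\ell$, are polynomials in $(p,d)$ with coefficients analytic in $\xi$. The index and the rank of a finite symmetric matrix are semialgebraic functions of its entries. This completes the proof of Theorem B, and hence that of Theorem A.

\section{Some consequences}

Along an analytic family the normal velocity $h$ contributes $\int_\Gamma uh\,ds$ to the variation of $E+\frac\Omega2J$. This integral vanishes if the areas $|D_j|$ are constant, because $u$ is constant on each $\Gamma_j$. In that case
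\begin{equation}\label{first}
d\Big(E+\frac\Omega2J\Big)=\frac J2\,d\Omega .
\end{equation}
By Green's formula, $|D_j|$ and $J$ are definable functions on each set $\Sigma$.

\begin{co}
For each $k$ there is a number $C(k)$ with the following property. For any $\Omega$ and any $a_1,\dots,a_N$, the V-states of index at most $k$ with angular velocity $\Omega$ and $|D_j|=a_j$ form at most $C(k)$ analytic families. On these V-states $E+\frac\Omega2J$ takes at most $C(k)$ values.
\end{co}

\begin{proof}
Restrict the map $(\Omega,|D_1|,\dots,|D_N|)$ to the part of $\Sigma$ where the index is at most $k$. Decompose its graph into cells, with the values of the map as first coordinates. Each non-empty fiber of a cell is an analytic family, on which $E+\frac\Omega2J$ is constant by \eqref{first}.
\end{proof}

Numerical studies represent V-states by curves relating energy, impulse and angular velocity \cite{SS,LW}. The complete diagram, including any V-states not yet discovered, is indeed made of curves and points.

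\begin{co}
Every V-state without holes has finite index. For each $k$, the pairs $(\Omega,J)$ of the simply connected V-states of area $\pi$ and index $k$ form a finite union of points and analytic arcs.
\end{co}

\begin{proof}
On a simply connected component of $D$, the function $u$ is strictly superharmonic and has constant boundary values. Hopf's lemma, which holds in $C^{1+\alpha}$ domains, gives $q>0$. For the second assertion, \eqref{first} yields $dJ\wedge d\Omega=0$ on each cell where the area is $\pi$. By Sard's theorem the set of pairs has measure zero. Being definable, it is a finite union of cells of dimension at most one.
\end{proof}

The last consequence concerns the limiting shapes computed in \cite{HHMV}. It shows that a corner, or a contact between the two boundaries, can only be approached with index tending to infinity.

\begin{co}
Fix $0<b<1$. A sequence of doubly connected V-states with $|D_1|=\pi$, $|D_2|=\pi b^2$ and bounded index has a subsequence converging in $C^{1+\alpha}$ to a doubly connected V-state of finite index.
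\end{co}

\begin{proof}
The sequence lies in some $\V(T_0)$. By \eqref{iso}, $|D_j|\le d_j^2\le T_0|D_j|$. By \eqref{iso} and \eqref{P12}, both $\mu$ and $1-\mu$ are at least $4\pi/T_0$. Since $u$ is constant on each $\Gamma_j$, we have $\Omega\int_Dz\,dA=\int_D\nabla u\,dA=0$, and so $|p_j|\le d_1$. Now use Lemma \ref{geo} and pass to the limit in \eqref{time}.
\end{proof}

\section{Conclusion}

Among V-states with $q>0$, a bound on the index is equivalent to a bound on the period, and either one leaves only finitely many analytic families. Under such a bound no boundary curve can become singular at its own scale.

Several questions are not settled here. We have not determined the dimension of the families, so we do not exclude a continuum of non-congruent V-states with the same angular velocity and areas. A V-state with holes may have $q\le0$ at some boundary point; its index is then infinite and Theorem A does not apply to it. Positive index does not by itself imply dynamical instability. Finally, the ellipses with axis ratio at most $3$ have index zero, and so does the disc when $\Omega\le1/4$. We expect that there are no other connected V-states of index zero. Theorems A and C show that any others are simply connected and lie in finitely many families.

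\end{document}
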